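\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\scal}{scal}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\diam}{diam}

\begin{document}

\title{Mean Curvature Flow of Complete Pinched Submanifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the mean curvature flow of complete noncompact $n$-dimensional submanifolds of Euclidean space satisfying $|A|^2\le \frac{1}{n-1}|H|^2$. The codimension is arbitrary, and neither bounded curvature nor properness is assumed. For $n\ge3$ we prove that a smooth solution exists and is unique among solutions with $|A|^2\le C/t$. Existence fails for every larger pinching constant. For $n\ge5$ we compute the maximal time from the volume growth of the initial submanifold, and prove that the flow is a shrinking cylinder, or has the bowl soliton as a blow-up limit, or converges after rescaling to a rotationally symmetric expander of codimension one.
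\end{abstract}

\maketitle

\section{Introduction}

Let $M$ be a connected $n$-manifold. A family of immersions
\[F:M\times[0,T)\to\R^{N}\]
is a mean curvature flow if $\partial_tF=H$, where $H$ is the trace of the second fundamental form $A$. Andrews--Baker \cite{AB} showed that for compact $M$ the condition $|A|^2\le c|H|^2$ is preserved when $c\le\frac4{3n}$. For $n\ge4$ they proved that a compact submanifold with $H\neq0$ and
\begin{equation}\label{eq:P}
|A|^2\le\frac1{n-1}|H|^2
\end{equation}
shrinks to a round point, which extends Huisken's theorem \cite{Hui} to high codimension. We call immersions satisfying \eqref{eq:P} \emph{pinched}. For $\frac1{n-1}<c<\frac4{3n}$, the singularities of compact flows are described by the planarity estimate of Naff \cite{Naf} (see also \cite{Lyn}) and the convexity estimate of Lynch--Nguyen \cite{LN}.

Lee--Naff--Zhu \cite{LNZ} and Ruatta \cite{Rua} have extended this theory to noncompact solutions, but there the solution is given in advance. Whether a complete submanifold of unbounded curvature can be flowed at all is a basic problem in high codimension \cite{Smo}. For hypersurfaces one has the interior estimates of Ecker--Huisken \cite{EH91}. Their known substitutes in high codimension require smallness of a local Lipschitz constant \cite{Wan,KL}, a Reifenberg constant \cite{Her} or the total curvature \cite{HW}. It is pointed out in \cite[Section 5]{LNZ} that the existence theory for the Ricci flow under pinching conditions had no known counterpart for mean curvature flow. Cheng--Lu \cite{CL} have since constructed local flows of hypersurfaces with pinched principal curvatures.

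In this paper we show that pinching alone gives existence, and we determine how the flow ends. A smooth flow on $M\times[0,T)$ will be called \emph{admissible} if $t|A|^2$ is bounded on $M\times[0,T']$ for every $T'<T$. We write $F_t=F(\cdot,t)$.

\begin{theorem}\label{thm:exist}
Let $n\ge3$ and let $F_0:M\to\R^N$ be a complete immersion. Suppose $F_0$ is pinched, or more generally that it has nonnegative sectional curvature and $|A|^2\le c|H|^2$ for some $c<\frac1{n-2}$. Then there is a unique maximal admissible flow starting from $F_0$, and its time slices are complete. If $n\ge4$ and $F_0$ is pinched, then so is every $F_t$.

For each $c>\frac1{n-1}$ there is a properly embedded hypersurface with $|A|^2\le c|H|^2$ from which no admissible flow starts.
\end{theorem}

A pinched submanifold has nonnegative sectional curvature, and hence at most two ends. Fix $o\in M$ and let $V(R)$ be the volume of the initial geodesic ball $B(o,R)$.

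\begin{theorem}\label{thm:time}
Let $n\ge5$, and let $F_0$ be complete, noncompact and pinched, with $m$ ends. Then there is a $\rho\in(0,\infty]$ such that
\[\lim_{R\to\infty}\frac{V(R)}R=m\,|S^{n-1}|\,\rho^{n-1},\]
and the maximal time of the flow is
\[T=\frac{\rho^2}{2(n-1)}.\]
In particular, the flow exists for all time if and only if the volume growth is superlinear.
\end{theorem}

The next result is a noncompact counterpart of the Andrews--Baker theorem. Let $v=\lim_{R\to\infty}V(R)/(\omega_nR^n)$ be the asymptotic volume ratio, where $\omega_n$ is the volume of the Euclidean unit ball.

\begin{theorem}\label{thm:limit}
In the setting of Theorem \ref{thm:time}, exactly one of the following holds.
\begin{enumerate}[(i)]
\item $M$ has two ends and the flow is a shrinking round cylinder $\R\times S^{n-1}$.
\item $M$ has one end and $v=0$. There is a sequence of rescalings about times $t_j\to T$ which converges smoothly to the bowl soliton in an $(n+1)$-dimensional subspace.
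\item $v>0$. Then $T=\infty$ and $|A|^2\le C(n,N,v)/t$. As $t\to\infty$, the immersions $t^{-1/2}F_t$ based at $o$ converge smoothly, up to rotations, to the convex rotationally symmetric expander in $\R^{n+1}$ with asymptotic volume ratio $v$. For $v=1$ this is a plane.
\end{enumerate}
\end{theorem}

The main new ingredient is a flatness estimate for the initial submanifold. However fast its curvature grows, it is uniformly close to a plane at small scales. The reason is that $A$ is controlled by the Ricci curvature in any two directions, and a tangent cone of a limit at infinity has two directions in which the Ricci curvature must vanish. In (iii), the reduction to codimension one comes from a separate argument about pairs of tangent planes. The restriction $n\ge5$ enters only through the classification of ancient solutions in \cite{Rua}. We do not address the optimal pinching constants for compact flows.

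Section \ref{sec:curv} collects the curvature inequalities and standard tools. The flatness estimate is proved in Section \ref{sec:flat}, and Theorem \ref{thm:exist} in Section \ref{sec:exist}. Sections \ref{sec:time} and \ref{sec:limit} contain the proofs of Theorems \ref{thm:time} and \ref{thm:limit}.

\section{Curvature inequalities}\label{sec:curv}

Throughout we assume $n\ge3$ and identify tangent vectors with their images in $\R^N$. Balls $B(p,r)$ are intrinsic. Along a flow, $d_t$, $B_t$ and $\vol_t$ refer to the metric $g_t$ induced by $F_t$.

\subsection{Consequences of pinching}
The first inequality below is due to B.-Y. Chen \cite{Che}.

\begin{lemma}\label{lem:alg}
Let $e_1,\dots,e_n$ be an orthonormal tangent frame and let $K$ denote sectional curvature.
\begin{enumerate}[(a)]
\item $2K(e_1,e_2)\ge\frac1{n-1}|H|^2-|A|^2$.
\item Assume \eqref{eq:P}, and let $A^\circ$ be the tracefree part of the restriction of $A$ to $e_1^\perp$. Then
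\[(n-2)\sum_i|A_{1i}|^2+(n-1)|A^\circ|^2\le2\Ric_{11}.\]
\item If $K\ge0$, then $\frac1{n-2}|H|^2-|A|^2\le\frac2{n-2}(\Ric_{11}+\Ric_{22})$.
\end{enumerate}
\end{lemma}

\begin{proof}
Part (a) follows from the Gauss equation and
\[|H|^2\le(n-1)\Big(|A_{11}+A_{22}|^2+\sum_{i>2}|A_{ii}|^2\Big).\]
For (b), put $H'=H-A_{11}$ and $b^2=\sum_{i>1}|A_{1i}|^2$. Then \eqref{eq:P} reads
\[|A_{11}|^2+2b^2+|A^\circ|^2\le\tfrac1{n-1}\big(|A_{11}|^2+2\langle A_{11},H'\rangle\big),\]
and we substitute $\langle A_{11},H'\rangle=\Ric_{11}+b^2$.

For (c), put $H''=A_{11}+A_{22}$. Since $\sum_{i,j>2}|A_{ij}|^2\ge\frac1{n-2}|H-H''|^2$, we have
\[\tfrac1{n-2}|H|^2-|A|^2\le\tfrac2{n-2}\langle H,H''\rangle-\sum_{i\le2}\sum_j|A_{ij}|^2.\]
This proves (c) for $n\ge4$. For $n=3$ the left-hand side equals $\scal=2(\Ric_{11}+\Ric_{22}-K(e_1,e_2))$.
\end{proof}

Every immersion allowed in Theorem \ref{thm:exist} therefore belongs, for some $\Gamma$, to the scale-invariant class $\mathcal P_\Gamma$ of complete immersions into $\R^N$ satisfying
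\begin{equation}\label{eq:two}
K\ge0,\qquad |A|^2\le\Gamma\big(\Ric(e_1,e_1)+\Ric(e_2,e_2)\big)
\end{equation}
for all orthonormal $e_1,e_2$. Since $\Ric\ge0$, the same inequality holds with a larger constant for unit vectors whose angle is bounded away from $0$ and $\pi$.

A complete pinched immersion with two ends is a round cylinder. Indeed, $M$ splits as $\R\times\Sigma$ with $\Sigma$ compact. By (b), the direction of the line is constant in $\R^N$ and $\Sigma$ is totally umbilic.

\subsection{Nonnegative curvature}
We use the following facts about complete $n$-manifolds with $K\ge0$; see \cite{BGP,CC,Col}. Pointed sequences subconverge in the Gromov--Hausdorff sense to nonnegatively curved Alexandrov spaces of dimension at most $n$, whose tangent and asymptotic cones are unique metric cones. Volumes of balls converge if the limit has dimension $n$, and tend to zero otherwise. Balls of almost Euclidean volume are Gromov--Hausdorff close to Euclidean balls.

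The segment inequality of \cite{CC} states that for $\Psi\ge0$, the average over $x,y\in B(p,r)$ of the integral of $\Psi$ along a minimising geodesic from $x$ to $y$ is at most $C(n)r$ times the average of $\Psi$ over $B(p,2r)$. Petrunin \cite{Pet} proved that $\int_{B(p,r)}\scal\le C(n)r^{n-2}$. In $\mathcal P_\Gamma$ this gives
\begin{equation}\label{eq:Pet}
\int_{B(p,r)}|A|^2\le C(n,\Gamma)\,r^{n-2}.
\end{equation}

If $p_j\to\infty$ in a fixed manifold, then after passing to a subsequence
\begin{equation}\label{eq:split}
(M,p_j)\to\R\times X,
\end{equation}
and $d(o,\cdot)-d(o,p_j)$ converges to the coordinate on $\R$. To see this, use the asymptotic cone to find $q_j$ with $d(p_j,q_j)\to\infty$ for which the comparison angle of $o\,p_j\,q_j$ at $p_j$ tends to $\pi$. By Toponogov's theorem the two segments from $p_j$ converge to a line, which splits off.

\subsection{Evolution equations}
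Along the flow, $\partial_tg=-2\langle H,A\rangle$ and $(\partial_t-\Delta)|A|^2\le C|A|^4$. The components of $F$ and the functions $|F-x|^2+2nt$, $x\in\R^N$, solve the heat equation. A local bound on $A$ gives interior bounds on all its derivatives, and these extend to the initial time when they hold initially. We use the resulting compactness theorem, and the maximum principle for bounded subsolutions on complete flows of bounded curvature.

\section{A flatness estimate}\label{sec:flat}

\begin{definition}
A complete immersion $F$ is \emph{$(\eps,r_0)$-flat} if the following hold for every $p\in M$.
\begin{enumerate}[(a)]
\item For each $r\le r_0$, the set $F(B(p,r))$ lies within distance $\eps r$ of an $n$-plane through $F(p)$.
\item $|F(p)-F(q)|\ge\frac12d(p,q)$ whenever $d(p,q)\le r_0$.
\end{enumerate}
It is \emph{flat at small scales} if for each $\eps>0$ it is $(\eps,r_0)$-flat for some $r_0>0$.
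\end{definition}

\begin{theorem}\label{thm:flat}
Every immersion in $\mathcal P_\Gamma$ is flat at small scales.
\end{theorem}

In the next four lemmas $F_j:M_j\to\R^N$ is a sequence in $\mathcal P_\Gamma$ with $F_j(p_j)=0$, and $(M_j,p_j)\to(Z,p)$. The maps $F_j$ are $1$-Lipschitz, so we may assume they converge to a map $F_\infty:Z\to\R^N$. We call the limit \emph{planar} if $F_\infty$ is an isometry onto an $n$-plane. By a diagonal argument, tangent and asymptotic cones of $Z$ are again limits of sequences in $\mathcal P_\Gamma$.

\begin{lemma}\label{lem:straight}
Suppose that for every $R$ there are functions $\Psi_j\ge0$ on $B(p_j,R)$, with averages tending to zero, which have the following property. If $\gamma_j\subset B(p_j,R)$ are geodesics with lengths bounded above and away from zero, and $\int_{\gamma_j}\Psi_j\to0$, then $\int_{\gamma_j}|A|\to0$. Then the limit is planar.
\end{lemma}

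\begin{proof}
By the segment inequality and volume comparison, any two distinct points of $Z$ are limits of the endpoints of minimising geodesics with $\int_{\gamma_j}\Psi_j\to0$. The total curvature of $F_j\circ\gamma_j$ tends to zero. Hence $F_\infty$ preserves distances, and its image is a closed convex set of dimension at most $n$.

Fix $R$. The geodesic flow preserves the Liouville measure, so there are $x_j\in B(p_j,1)$ for which the average over unit vectors $w$ of $\int_0^R\Psi_j(\exp_{x_j}sw)\,ds$ tends to zero. Here $\Psi_j$ is taken on $B(p_j,R+2)$. Outside a set of directions whose measure tends to zero, we obtain
\[F_j(\exp_{x_j}Rw)-F_j(x_j)-Rw\to0.\]
Thus $F_\infty(Z)$ contains a round $(n-1)$-sphere of radius $R$ centred in the closed unit ball. As $R$ is arbitrary, it is an $n$-plane.
\end{proof}

\begin{lemma}\label{lem:R2}
If $Z=\R^2\times Y$, then the limit is planar.
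\end{lemma}

\begin{proof}
By \cite{CC} there are harmonic functions $u^1,u^2$ on $B(p_j,2R)$ for which the average of $|\langle\nabla u^a,\nabla u^b\rangle-\delta_{ab}|$ tends to zero. There are also cutoff functions for $B(p_j,R)\subset B(p_j,2R)$ with uniformly bounded Laplacian. Neither statement requires a lower volume bound. Integrate the Bochner formula for $|\nabla u^a|^2-1$ against the cutoff. This shows that the average over $B(p_j,R)$ of
\[\Psi_j=\sum_{a,b}|\langle\nabla u^a,\nabla u^b\rangle-\delta_{ab}|+\sum_a\big(|\nabla^2u^a|^2+\Ric(\nabla u^a,\nabla u^a)\big)\]
tends to zero.

Let $\gamma_j$ be as in Lemma \ref{lem:straight}. The two gradients are almost orthonormal at some point of $\gamma_j$. They are then almost orthonormal at every point, because $\int_{\gamma_j}|\nabla^2u^a|\to0$. By \eqref{eq:two} we have $|A|^2\le C\Psi_j$ along $\gamma_j$, and Lemma \ref{lem:straight} applies.
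\end{proof}

\begin{lemma}\label{lem:radial}
Suppose $Z$ is an $n$-dimensional metric cone with vertex $q$. Let $q_j\to q$ and $0<a<R$. Outside a set of volume $o(1)$, every point of $B(q_j,R)\setminus B(q_j,a)$ lies on a unit-speed minimising geodesic $\gamma:[0,2R]\to M_j$ from $q_j$ with
\[\int_a^R\Ric(\gamma',\gamma')\,ds\le o(1).\]
In particular, if $r=d(q_j,\cdot)$, then $\Ric(\nabla r,\nabla r)\to0$ in measure on balls of fixed radius.
\end{lemma}

\begin{proof}
Write the volume form in polar coordinates as $(sh(s,w))^{n-1}ds\,dw$, with $h=0$ beyond the cut locus. Then $h\le1$ is nonincreasing in $s$, and before the cut locus
\[(s^2h')'\le-\tfrac1{n-1}s^2h\Ric(\gamma',\gamma').\]
Integrating over $[0,R]$ bounds $s^2h'$ from above on $[R,2R]$. If $h(2R)>0$, a second integration gives
\begin{equation}\label{eq:Ricc}
\int_0^Rs^2\Ric(\gamma',\gamma')\,ds\le2(n-1)R\Big(1-\frac{h(2R)}{h(R)}\Big).
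\end{equation}

By volume convergence, the monotone functions $s\mapsto\int h^{n-1}dw$ converge to a constant on $(0,\infty)$. So there are positive $\eta_j\to0$ with
\[\int\big(h(a)^{n-1}-h(2R)^{n-1}\big)\,dw\le\eta_j^2.\]
The directions with $h(2R)\le(1-\eta_j)h(a)$ account for volume at most $R^n\eta_j$ in the annulus. In all other directions we apply \eqref{eq:Ricc}.
\end{proof}

\begin{lemma}\label{lem:cone}
If $Z=\R\times Y$, where $Y$ is a metric cone other than a point, then the limit is planar.
\end{lemma}

\begin{proof}
A tangent cone at a point off the axis $\R\times\{\text{vertex}\}$ splits off $\R^2$, so it is $\R^n$ by Lemma \ref{lem:R2}. Hence $Z$ has dimension $n$.

The space $Z$ is a cone about each of two distinct points $q,q'$ of the axis. Let $r,r'$ be the distances from approximating points of $M_j$. At a point $x$ off the axis, the segments from $q$ and $q'$ meet at an angle in $(0,\pi)$, and they extend as minimising geodesics beyond $x$. Angles between extendable geodesics converge under a lower curvature bound. So on bounded sets at a definite distance from the axis, the angle between $\nabla r$ and $\nabla r'$ stays away from $0$ and $\pi$.

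The axis has measure zero. Lemma \ref{lem:radial} and \eqref{eq:two} therefore show that $|A|\to0$ in measure on balls of fixed radius. By \eqref{eq:Pet} the convergence holds in $L^1$. Now apply Lemma \ref{lem:straight} with $\Psi_j=|A|$.
\end{proof}

We also need to know that the cross-section $X$ in \eqref{eq:split} cannot be small.

\begin{lemma}\label{lem:neck}
Let $M$ be complete with $K\ge0$ and one end. Suppose $X$ in \eqref{eq:split} is compact, and set
\[\sigma=\liminf_{L\to\infty}\,\liminf_{j\to\infty}\frac{\vol B(p_j,L)}{2L}.\]
Then $\vol B(x,R)\le2R\sigma$ for all $x$ and $R$, and $\limsup_{R\to\infty}V(R)/R\le\sigma$. In particular, $X$ is not a point.
\end{lemma}

\begin{proof}
The function $d(o,\cdot)$ has no critical points outside a compact set \cite{Gro}. As $M$ has one end, its level set $S_j$ through $p_j$ is connected for large $j$. By \eqref{eq:split}, $S_j\subset B(p_j,D)$ with $D=\diam X+1$.

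Fix a ball $E$ and a number $L$. Take $j$ large, and then $q$ far beyond $S_j$. Every minimising geodesic from $q$ to $E$ crosses $S_j$. Its portion where $|d(q,\cdot)-d(q,p_j)|\le L$ lies in $B(p_j,L+2D)$ and is traversed before $E$ is reached. Volume comparison in polar coordinates about $q$ gives, as $q\to\infty$,
\[\vol E\le(1+o(1))\,\Big(\sup_Ed(q,\cdot)-\inf_Ed(q,\cdot)\Big)\frac{\vol B(p_j,L+2D)}{2L}.\]
This proves the first inequality. Hence $\sigma>0$, and $X$ is not a point.

Since the $S_j$ have bounded diameter, the asymptotic cone of $M$ is a half-line. So for $R$ large, every point of $B(o,R)$ is within $o(R)$ of a minimising geodesic from $o$ to $q$. The oscillation of $d(q,\cdot)$ on $B(o,R)$ is then at most $R+o(R)$, which gives the second inequality.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:flat}]
We first claim that
\begin{equation}\label{eq:ratio}
\inf_{p\in M}\frac{\vol B(p,r)}{\omega_nr^n}\to1\qquad\text{as }r\to0.
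\end{equation}
Otherwise there are $\delta>0$, points $p_j$ and radii $r_j\to0$ at which the ratio is at most $1-\delta$. Then $p_j\to\infty$, and we may assume \eqref{eq:split}. The factor $X$ is not a point, by Lemma \ref{lem:neck} if $M$ has one end and by the splitting theorem otherwise. Lemma \ref{lem:cone} shows that the tangent cone of $\R\times X$ at its base point is $\R^n$. By volume convergence there is a fixed $s>0$ such that $B(p_j,s)$ has volume ratio greater than $1-\delta$ for large $j$. This contradicts the Bishop--Gromov inequality.

By \eqref{eq:ratio}, for any $p_j$ and any $r_j\to0$ the rescaled manifolds $(r_j^{-1}M,p_j)$ converge to $\R^n$. The limit is planar by Lemma \ref{lem:R2}. So neither condition in the definition of flatness can fail along a sequence of scales tending to zero.
\end{proof}

\section{Existence and uniqueness}\label{sec:exist}

We now flow any complete immersion which is flat at small scales. For compact embedded Reifenberg sets, the corresponding result is due to Hershkovits \cite{Her}. As our immersions need not be embedded or proper, we construct local flows on shrinking domains, following the scheme of Hochard \cite{Hoc} and Simon--Topping \cite{ST} for the Ricci flow. Related constructions appear in \cite{CL,HW}.

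\subsection{Local estimates}
If a flow satisfies $|A|^2\le\Lambda/t$, then
\begin{equation}\label{eq:disp}
|F_t-F_0|\le D\sqrt t,\qquad D=2\sqrt{n\Lambda}.
\end{equation}
Suppose also that $F_0$ is $(\eps,r_0)$-flat. Then
\begin{equation}\label{eq:conf}
d_0(p,q)\le2|F_t(p)-F_t(q)|+4D\sqrt t\qquad\text{whenever }d_0(p,q)\le r_0.
\end{equation}
By continuity, a path from $p$ whose $F_t$-image stays within distance $s$ of $F_t(p)$ remains in $\bar B_0(p,2s+4D\sqrt t)$, provided this radius is less than $r_0$.

\begin{lemma}\label{lem:improve}
Given $\Lambda\ge1$ and $\delta>0$, there are $L$ and $\eps>0$ with the following property. Let $F_0$ be $(\eps,r_0)$-flat and let $L\sqrt{t_0}\le r_0$. Let $F$ be a flow on $B_0(p,L\sqrt{t_0})\times[0,t_0]$ which starts from $F_0$ and satisfies $|A|^2\le\Lambda/t$. Then $\bar B_{t_0}(p,5\sqrt{t_0})$ is compact, and
\[|\nabla^iA|(p,t_0)\le\delta\,t_0^{-(i+1)/2},\qquad0\le i\le3.\]
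\end{lemma}

\begin{proof}
Normalise so that $t_0=1$ and $F_0(p)=0$. For large $L$, compactness follows from \eqref{eq:conf}. Likewise the interior estimates apply on the time interval $[\frac12,1]$, and bound every derivative of $A$ on $B_1(p,1)$ in terms of $\Lambda$.

Let $P$ be the plane approximating $F_0(B_0(p,L))$, and let $e$ be a unit vector normal to $P$. The function $\langle F,e\rangle$ is at most $\eps L$ initially and at most $\eps L+D$ everywhere. On $\partial B_0(p,L-1)$ we have $|F|\ge L/4$ for large $L$. The maximum principle gives
\[\langle F,e\rangle\le\eps L+16DL^{-2}\big(|F|^2+2nt\big).\]
Choosing first $L$ and then $\eps$, we make $F_1(B_1(p,1))$ lie as close to $P$ as we wish. By interpolation, $F_1$ is near $p$ a graph over $P$ with arbitrarily small $C^5$ norm.
\end{proof}

\begin{lemma}\label{lem:extend}
There is a $\delta_0=\delta_0(n,N)>0$ with the following property. Let $G:U\to\R^N$ be an immersion with $|\nabla^iA|\le\delta_0$ for $i\le3$. Let $E\subset U$ be a set whose closed $5$-neighbourhood is compact. Then there is a smooth flow starting from $G$, defined on a neighbourhood of $E$ for $0\le t\le1$, with $|A|^2\le\frac12$.
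\end{lemma}

\begin{proof}
Write $E_s$ for the $s$-neighbourhood of $E$. For a small normal section $u$, the immersions $G+u$ move by mean curvature up to tangential terms exactly when
\[\partial_tu-\Delta u=\mathcal N(u).\]
Here $\Delta$ is the normal Laplacian of $G$, and $\mathcal N$ is a quasilinear operator with $\mathcal N(0)=H$ whose linearisation at zero has coefficients of size $O(\delta_0)$. Let $\|\cdot\|$ be the parabolic $C^{2,\alpha}$ norm on $E_3\times[0,1]$, measured in graphical charts of unit size. For $\|u\|,\|u'\|$ small we have $\|\mathcal N(0)\|_{C^\alpha}\le C\delta_0$ and
\[\|\mathcal N(u)-\mathcal N(u')\|_{C^\alpha}\le C(\delta_0+\|u\|+\|u'\|)\|u-u'\|.\]

Choose a compact smooth domain $\Omega\supset E_4$, and a $1$-Lipschitz function $\chi$ which equals $1$ on $E_1$ and vanishes outside $E_2$. Given $u$, solve $(\partial_t-\Delta)w=\chi\mathcal N(u)$ on $\Omega$ with zero initial and boundary values. The maximum principle and the interior Schauder estimates give $\|w\|\le C\|\mathcal N(u)\|_{C^\alpha}$, with $C$ independent of $\Omega$. So for small $\delta_0$ the map $u\mapsto w$ is a contraction of a ball of radius $C\delta_0$.

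Its fixed point solves the equation on $E_1$, and is smooth there up to $t=0$. The tangential velocity is $O(\delta_0)$, so we can remove it by an ODE on $E_{1/2}$.
\end{proof}

\subsection{Construction of the flow}

\begin{proposition}\label{prop:exist}
If $F_0$ is flat at small scales, there is a smooth flow on $M\times[0,T_0]$, for some $T_0>0$, which starts from $F_0$, has complete time slices and satisfies $|A|^2\le1/t$. If $F_0$ has bounded curvature, so does this flow.
\end{proposition}

\begin{proof}
Take $L$ and $\eps$ from Lemma \ref{lem:improve} with $\Lambda=1$ and $\delta=\delta_0$. We may assume $L>16\sqrt n$. Choose $r_0$ so that $F_0$ is $(\eps,r_0)$-flat, and put $T_0=r_0^2/L^2$.

Fix $R$ and put $R_1=R+8r_0$. If $t_1=2^{-l}T_0$ is small enough, Lemma \ref{lem:extend} applied to $t_1^{-1/2}F_0$ gives a flow on $B_0(o,R_1)\times[0,t_1]$ with $|A|^2\le1/t$. Suppose we have such a flow on $B_0(o,R_i)\times[0,t_i]$, with $t_i\le T_0/2$. Lemma \ref{lem:improve} gives the derivative bounds needed in Lemma \ref{lem:extend}, at scale $\sqrt{t_i}$, on $B_0(o,R_i-L\sqrt{t_i})$. The flow therefore extends, with $|A|^2\le1/t$, to
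\[B_0(o,R_{i+1})\times[0,t_{i+1}],\qquad R_{i+1}=R_i-3L\sqrt{t_i},\quad t_{i+1}=2t_i.\]
It is smooth across $t_i$ because the equation determines all time derivatives. The total loss of radius is less than $8r_0$, so we obtain a flow on $B_0(o,R)\times[0,T_0]$.

We next bound these flows up to $t=0$, independently of $R$. Given $p$, choose $r\le r_0$ with $|A|\le1/r$ on $\bar B_0(p,r)$ initially. Let $2S$ be the maximum of $(r-d_0(p,q))|A|(q,t)$ on $\bar B_0(p,r)\times[0,T_0]$, attained at $(q,t_*)$. Suppose $S\ge8\sqrt n$, and rescale so that $|A|(q,t_*)=1$. Then $t_*\le1$. On $\bar B_0(q,S)$ we have $|A|\le2$ up to time $t_*$, and $|A|\le1/S$ initially. On the boundary of this ball, $|F-F_0(q)|\ge S/4$. As $e^{-Ct}|A|^2$ is a subsolution of the heat equation,
\[e^{-Ct}|A|^2\le S^{-2}+64S^{-2}\big(|F-F_0(q)|^2+2nt\big).\]
Evaluating at $(q,t_*)$ gives $S\le C(n,N)$. Hence $|A|\le C/r$ on $B_0(p,r/2)\times[0,T_0]$.

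The derivative estimates now give a smooth subsequential limit as $R\to\infty$, with the stated curvature bounds. By \eqref{eq:conf}, the tail of a path of finite $g_t$-length stays in a $g_0$-ball of radius $r_0$. So $g_t$ is complete.
\end{proof}

\subsection{Uniqueness}
If $F_0$ is flat at small scales, Lemma \ref{lem:improve} shows that every admissible flow from $F_0$ satisfies
\begin{equation}\label{eq:small}
t\sup_M|A|^2\to0,\qquad t^{-1/2}\sup_M|F_t-F_0|\to0\qquad\text{as }t\to0.
\end{equation}
Its time slices are complete, by \eqref{eq:conf} for small times and by the curvature bound afterwards. We compare two flows using the squared distance, as in \cite{AS,Her}. For uniqueness under other hypotheses see \cite{CY,LM}.

\begin{proposition}\label{prop:unique}
If $F_0$ is flat at small scales, any two admissible flows $F,\tilde F$ from $F_0$ agree for as long as both exist.
\end{proposition}

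\begin{proof}
For small $t$, let $\Sigma(p,t)$ be the component containing $p$ of the set where $|\tilde F_t-\tilde F_t(p)|<\sqrt t$. By \eqref{eq:small}, its image is a graph with curvature $o(t^{-1/2})$, and $F_t(p)$ is within $o(\sqrt t)$ of its centre. So $F_t(p)$ has a unique nearest point $\tilde F_t(\phi_t(p))$ on this graph, and $\phi_t(p)$ is smooth in $(p,t)$. Write
\[F_t(p)-\tilde F_t(\phi_t(p))=s\nu,\qquad|\nu|=1,\qquad\eta=\tfrac12s^2.\]

Let $\kappa_i$ be the eigenvalues of $\langle\tilde A,\nu\rangle$. Half the squared distance to the moving graph has time derivative $-s\sum\kappa_i$. Its Hessian has the $n$ eigenvalues $-s\kappa_i/(1-s\kappa_i)$, and all the others equal $1$. The trace over any $n$-plane is at least the sum of the $n$ smallest eigenvalues. Thus for small $t$,
\[(\partial_t-\Delta)\eta\le\sum_i\frac{s^2\kappa_i^2}{1-s\kappa_i}\le4|\tilde A|^2\eta\le\frac\eta{2t}.\]
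So $t^{-1/2}\eta$ is a bounded subsolution which tends to zero uniformly as $t\to0$. Hence $\eta=0$ and $F_t=\tilde F_t\circ\phi_t$.

Both velocities are normal, so $\partial_t\phi_t=0$. By \eqref{eq:conf}, $\phi_t(p)\to p$ as $t\to0$. The flows therefore agree for a short time. The argument can be restarted at any later time, since a complete immersion of bounded curvature is flat at small scales.
\end{proof}

There is thus a unique maximal admissible flow. By Proposition \ref{prop:exist}, if $T<\infty$ then its curvature is unbounded as $t\to T$.

\subsection{Preservation of pinching}
The bound \eqref{eq:small} on $|A|^2$ need not be integrable in time, so we localise the maximum principle, in the spirit of \cite{LT}.

\begin{proposition}\label{prop:pres}
If $n\ge4$ and $F_0$ is complete and pinched, then its admissible flow is pinched.
\end{proposition}

\begin{proof}
Let $Q=|A|^2-\frac1{n-1}|H|^2$. Since $\frac1{n-1}\le\frac4{3n}$, the computation in \cite[Section 3]{AB} shows that $(\partial_t-\Delta)Q$ is at most a homogeneous quartic polynomial in $A$ which is nonpositive where $Q=0$. As $Q$ is a nondegenerate quadratic form, zero is a regular value of $Q$ on the sphere $|A|=1$. Hence
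\[(\partial_t-\Delta)Q\le C|A|^2Q\qquad\text{where }Q\ge0.\]
By \eqref{eq:small}, for small times $u=t^{-1/2}\max\{Q,0\}$ is a subsolution of the heat equation with $u\le t^{-3/2}$. The flow is smooth at $t=0$, so $u\to0$ on compact sets as $t\to0$.

Fix $p$. The function $\psi(\cdot,s)=(|F_s-F_0(p)|^2+(2n+12)s)^4$ is a supersolution. For small $t$ it is at least $4^{-8}t^2$ on $\partial B_0(p,t^{1/4})\times[t/2,t]$, and $\psi(p,t)\le Ct^4$. Using $Ct^{-7/2}\psi$ as a barrier we find
\[u(p,t)\le\sup_{B_0(p,t^{1/4})}u(\cdot,t/2)+Ct^{1/2}.\]
We iterate this inequality. The radii are summable, so all the points involved stay in a compact set, and $u(p,t)\le Ct^{1/2}$ with $C$ independent of $p$. The global maximum principle now gives $u=0$ for small times. For later times the curvature is bounded on compact time intervals, and the maximum principle applies directly to $Q$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:exist}]
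The first part follows from Lemma \ref{lem:alg}, Theorem \ref{thm:flat} and Propositions \ref{prop:exist}--\ref{prop:pres}.

For the second, consider the hypersurface $|y|=f(z)=\eps(1+z^2)^{-1/2}$ in $\R^n\times\R$. The ratio of its axial principal curvature to the others is $-ff''/(1+f'^2)=O(\eps^2)$. So it satisfies $|A|^2\le c|H|^2$ for small $\eps$.

Suppose a flow from it is proper on $M\times[0,t_0]$. By \eqref{eq:disp}, this would hold for an admissible flow. The maximum principle for $|F-x|^2+2nt$ shows that $|y|$ stays bounded. For every $z_0$, the function
\[|y|^2-(z-z_0)^2+2(n-2)t\]
is a subsolution which tends to $-\infty$ at infinity. Its initial supremum tends to zero as $|z_0|\to\infty$. But $F_{t_0}(M)$ is connected and unbounded, so it meets $\{z=z_0\}$ for arbitrarily large $|z_0|$. This forces $t_0=0$.
\end{proof}

\section{The maximal time}\label{sec:time}

From now on $n\ge5$, and $F$ is the maximal admissible flow of a complete noncompact pinched immersion. The use of Petrunin's estimate in the next lemma follows Cabezas-Rivas--Wilking \cite{CRW}, who related the lifespan of nonnegatively curved Ricci flows to volume growth.

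\begin{lemma}\label{lem:dist}
The metric $g_t$ is nonincreasing. There is a $C=C(n)$ such that for $0\le s\le t<T$,
\begin{gather}
0\le d_0-d_t\le C\int_0^t\sup_M|A|\,d\tau,\label{eq:dist}\\
\vol_tB_t(p,r)\ge\vol_sB_s(p,r)-Cr^{n-2}(t-s).\label{eq:vol}
\end{gather}
\end{lemma}

\begin{proof}
The Gauss equation and Lemma \ref{lem:alg}(b) give $0\le\langle H,A\rangle\le\frac n{n-2}\Ric$. By the second variation formula, the integral of $\Ric(\gamma',\gamma')$ along a minimising geodesic is at most $C\sup|A|$ \cite[Section 17]{Ham}. This proves \eqref{eq:dist}.

For $\tau\ge s$, the fixed set $B_s(p,r)$ lies in $B_\tau(p,r)$. Its volume therefore decreases at a rate of at most $\int_{B_\tau(p,r)}|H|^2$, and \eqref{eq:vol} follows from \eqref{eq:Pet}.
\end{proof}

\subsection{Ancient limits}
To apply the classification of ancient solutions we need properness. The following argument is a version of the Sturm comparison behind the injectivity criterion for curves in \cite{CG}.

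\begin{lemma}\label{lem:proper}
A complete pinched immersion $G$ with $|A|\le1$ is proper.
\end{lemma}

\begin{proof}
Let $\gamma:[0,\ell]\to M$ be a unit-speed minimising geodesic with $\ell\ge2$, and put $k(s)=\frac1{n-1}\Ric(\gamma',\gamma')$. The $(n-1)$-th root of the polar volume density from one endpoint is a positive function $f$ on $(0,\ell)$ with $f''\le-kf$. Keep this function, and orient $\gamma$ so that $f(\ell-1)\ge f(1)$.

Let $r(s)=|G(\gamma(s))-G(\gamma(0))|$, and let $\alpha$ be the angle between $\gamma'$ and the chord. Where $r>0$, Lemma \ref{lem:alg}(b) gives
\[r''\ge\frac{\sin^2\alpha}r-|A(\gamma',\gamma')|\sin\alpha\ge-\tfrac14|A(\gamma',\gamma')|^2r\ge-\theta kr,\qquad\theta=\frac{n-1}{2(n-2)}<1.\]
The function $u=f^\theta s^{1-\theta}$ satisfies $u''\le-\theta ku$. So $r'u-ru'$ is nondecreasing. Its lower limit at $s=0$ is nonnegative, because $u\to0$ and $su'\le u$ by concavity. Hence $r/u$ is nondecreasing, and in particular $r$ stays positive. Since $r(1)\ge\frac12$, we obtain $r(\ell)\ge\frac12(\ell-1)^{1-\theta}-1$.
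\end{proof}

We use the following result of Ruatta \cite[Theorem 1.1 and Remark 1.3]{Rua}, which rests on the classification of convex ancient hypersurface flows. Consider a connected ancient flow for which $(p,t)\mapsto(F(p,t),t)$ is proper and $|A|^2\le c|H|^2$ with $c<\frac4{3n}$. It is either a static plane, or a convex hypersurface flow in an affine $(n+1)$-plane whose blow-down is a cylinder $\R^k\times S^{n-k}$. If $k\le1$, it is a shrinking sphere, a compact ancient oval, a shrinking cylinder or the bowl soliton.

\begin{proposition}\label{prop:ancient}
A complete connected noncompact pinched ancient flow with bounded curvature is a plane, a shrinking cylinder $\R\times S^{n-1}$ or the bowl soliton. If a time slice has Euclidean volume growth, it is a plane.
\end{proposition}

\begin{proof}
Properness follows from Lemma \ref{lem:proper} and the bound on $H$. We have $\frac1{n-1}<\frac4{3n}$ because $n\ge5$. The blow-down of a nonflat flow satisfies \eqref{eq:P}, so $k\le1$.
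\end{proof}

\subsection{The flow at spatial infinity}

\begin{lemma}\label{lem:infty}
Every sequence $p_j\to\infty$ has a subsequence for which one of the following holds for all $t\in[0,T)$.
\begin{enumerate}[(a)]
\item $(M,g_t,p_j)$ converges to $\R^n$.
\item $(M,g_t,p_j)$ converges to the round cylinder of radius $\sqrt{r^2-2(n-1)t}$, for some constant $r$ with $r^2\ge2(n-1)T$.
\end{enumerate}
\end{lemma}

\begin{proof}
We may assume that $(M,g_0,p_j)\to Z=\R\times X$, and that the flows converge smoothly on $(0,T)$ to a complete pinched flow $\hat M_t$. By \eqref{eq:dist}, there is a correspondence between $Z$ and $\hat M_t$ which distorts distances by a bounded amount. This amount tends to zero as $t\to0$.

If $X$ is noncompact, the asymptotic cone of $Z$ is $\R^n$ by Lemma \ref{lem:cone}. The same is then true of $\hat M_t$, so $\hat M_t$ is Euclidean by volume comparison. Letting $t\to0$ gives $Z=\R^n$.

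If $X$ is compact, $\hat M_t$ has two ends and is a round cylinder. The evolution equation $\partial_t|H|^2=\frac2{n-1}|H|^4$ gives the stated radius, and letting $t\to0$ identifies $Z$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:time}]
If $M$ has two ends, $F_0$ is a round cylinder and the claim follows from uniqueness. Suppose $M$ has one end. Let $\rho$ be the infimum of the constants $r$ arising in Lemma \ref{lem:infty}(b), with $\rho=\infty$ if there are none.

Lemma \ref{lem:neck} gives $\rho>0$ and $\limsup V(R)/R\le|S^{n-1}|\rho^{n-1}$. For the reverse inequality, place disjoint balls of radius $L$ at intervals $2L$ along a ray. By Lemma \ref{lem:infty}, the lower limit of their volumes is at least the volume of an $L$-ball in the cylinder of radius $\rho$, or in $\R^n$ if $\rho=\infty$. Letting $L\to\infty$ gives $\liminf V(R)/R\ge|S^{n-1}|\rho^{n-1}$.

Lemma \ref{lem:infty} also shows $2(n-1)T\le\rho^2$. Suppose the inequality is strict, and choose $r_1>0$ with $r_1^2\le\rho^2-2(n-1)T$. By the same lemma there is a $v_0=v_0(n)>0$ such that, for each $s<T$,
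\[\vol_sB_s(p,r_1)\ge v_0r_1^n\]
for all $p$ outside a compact set depending on $s$. Fix $s>0$ so close to $T$ that $C(T-s)\le\frac12v_0r_1^2$. By \eqref{eq:vol}, the same points satisfy $\vol_tB_t(p,r_1)\ge\frac12v_0r_1^n$ for all $t\in[s,T)$. Distances do not increase, so every other point remains within a bounded distance of one of these. Volume comparison now gives a $v_1>0$ with
\[\vol_tB_t(p,r)\ge v_1r^n\qquad\text{for all }p\in M,\ r\le r_1,\ t\in[s,T).\]

Since $T<\infty$, we can choose $(x_j,t_j)$ with $|A|(x_j,t_j)\ge\frac12\sup_{M\times[s,t_j]}|A|\to\infty$. Rescaling about these points gives a nonflat complete pinched ancient flow with bounded curvature and Euclidean volume growth. This contradicts Proposition \ref{prop:ancient}.
\end{proof}

\section{Singularity formation and long-time behaviour}\label{sec:limit}

Case (i) of Theorem \ref{thm:limit} has already been settled. We treat the other two in turn.

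\subsection{Translating limits}

\begin{proof}[Proof of Theorem \ref{thm:limit}(ii)]
We first show that the flow is of type II.

Suppose $T=\infty$ and $|A|^2\le C/t$. Then $B_t(o,\sqrt t)$ contains a graph over a disc of radius comparable to $\sqrt t$, so its volume is at least $C^{-1}t^{n/2}$. By Lemma \ref{lem:dist}, this set lies in $B_0(o,C\sqrt t)$ and its volume was no smaller initially. This contradicts $v=0$.

Suppose instead that $T<\infty$ and $|A|^2\le C/(T-t)$ near $T$. Lemmas \ref{lem:neck} and \ref{lem:infty} give
\[\vol_tB_t(x,R)\le2R\,|S^{n-1}|\big(2(n-1)(T-t)\big)^{(n-1)/2}.\]
Take any $(x_j,t_j)$ with $t_j\to T$ and rescale by $(T-t_j)^{-1/2}$. A subsequence converges to an ancient flow with linear volume growth, which is a cylinder by Proposition \ref{prop:ancient}. So for $t$ close to $T$, every point is the centre of an arbitrarily fine neck. Chaining these necks together shows that the noncompact manifold $M$ has two ends, contrary to assumption.

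We now use Hamilton's point selection \cite[Section 16]{Ham}. Take $T_j\nearrow T$. By what we have shown, the supremum of
\[\frac{t(T_j-t)}{T_j}|A|^2\]
over $M\times[0,T_j]$ is finite and tends to infinity with $j$. Choose $(x_j,t_j)$ where at least half of it is attained, and put $L_j=|A|(x_j,t_j)$. Then $t_jL_j^2\to\infty$ and $(T_j-t_j)L_j^2\to\infty$, and $t_j\to T$ by admissibility. The flows rescaled by $L_j$ subconverge to a nonflat noncompact pinched flow which exists for all real times and has $|A|^2\le2$. By Proposition \ref{prop:ancient} it is the bowl soliton.
\end{proof}

\subsection{The asymptotic cone}
The following result does not use the flow.

\begin{proposition}\label{prop:round}
Let $F_0$ be complete and pinched with $v>0$ and $F_0(o)=0$, and let $\lambda_j\to0$. After passing to a subsequence, $F_j=\lambda_jF_0$ converges to a map $F_\infty$ on the asymptotic cone of $M$ whose image lies in
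\[\mathcal C=\{s(e+w):\ s\ge0,\ w\in W,\ |w|^2=1-|e|^2\},\]
for some $n$-dimensional subspace $W$ and some vector $e\perp W$.
\end{proposition}

\begin{proof}
On the rescaled manifolds put $r=d(o,\cdot)$ and $\xi=\nabla r$. Let $\Pi_j(x)$ be the orthogonal complement of $\xi$ in $T_xM$, regarded as an $(n-1)$-dimensional subspace of $\R^N$. Convergence in measure will refer to the volume measures weighted by $e^{-r}$.

By Lemma \ref{lem:radial}, $\Ric(\xi,\xi)\to0$ in measure. By Lemma \ref{lem:alg}(b), the geodesics in Lemma \ref{lem:radial} become straight in $\R^N$ on $[a,R]$. As $a$ is arbitrary,
\begin{equation}\label{eq:radial}
F_j/r-\xi\to0\quad\text{in measure},
\end{equation}
and so $|F_\infty|=r$. Define
\[\Psi_j=\Ric(\xi,\xi)^{1/2}+|A|\,|F_j/r-\xi|,\qquad\Theta_j=1+|A|+|A|/r.\]
On balls of fixed radius, \eqref{eq:Pet} shows that $\Psi_j\to0$ in $L^1$. It also shows that $\Theta_j$ is bounded in $L^1$, since $1/r$ is bounded in $L^2$.

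\emph{Step 1: pairs of tangent planes.} For tangent vectors $X,Y$ of length at most one, Lemma \ref{lem:alg}(b) gives
\begin{equation}\label{eq:umb}
|A(X,Y)|\le C|A|\big(|\langle X,Y\rangle|+|\langle X,\xi\rangle|\big)+C\Ric(\xi,\xi)^{1/2}.
\end{equation}
Let $\gamma$ be a minimising geodesic from $x$ to $y$, and let $E\in\R^N$ be a fixed unit vector. Along $\gamma$,
\[\nabla^\perp_{\gamma'}E^\perp=-A(E^\top,\gamma'),\qquad\langle E,\gamma'\rangle'=\langle E^\perp,A(\gamma',\gamma')\rangle,\qquad\langle E,F_j\rangle'=\langle E,\gamma'\rangle.\]
By \eqref{eq:umb}, the quantity $\zeta=|E^\perp|+|\langle E,\gamma'\rangle|+|\langle E,F_j\rangle|$ satisfies $\zeta'\le C\Theta_j\zeta+C\Psi_j$. It vanishes at $x$ for all $E$ in a subspace of dimension $n-2$. For these $E$,
\[\zeta(y)\le C\exp\Big(C\int_\gamma\Theta_j\Big)\int_\gamma\Psi_j.\]
By the segment inequality, the right-hand side tends to zero in measure as a function of $(x,y)$. In view of \eqref{eq:radial}, for most pairs this subspace is almost contained in both $\Pi_j(x)$ and $\Pi_j(y)$.

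Push the weighted measures forward to the Grassmannian by $\Pi_j$, and let $\mathcal S$ be the support of a subsequential limit. Since the following condition is closed, we have shown that
\begin{equation}\label{eq:pair}
\dim(\Pi\cap\Pi')\ge n-2\qquad\text{for all }\Pi,\Pi'\in\mathcal S.
\end{equation}

\emph{Step 2: linear algebra.} We claim that either all planes in $\mathcal S$ contain a common $(n-2)$-dimensional subspace, or they all lie in a common $n$-dimensional subspace. This is clear if $\mathcal S$ has one element. Otherwise take two distinct members, with intersection $U$ and sum $W$. By \eqref{eq:pair}, each member of $\mathcal S$ contains $U$ or lies in $W$. A plane with only the first property and a plane with only the second meet in a proper subspace of $U$, which violates \eqref{eq:pair}. This proves the claim.

\emph{Step 3: the two cases.} Suppose a unit vector $E$ lies in every plane of $\mathcal S$, and let $u_j=\langle E,F_j\rangle$. Then $|\nabla u_j|\to1$ in measure. By \eqref{eq:radial}, $u_j\to0$ in measure, and hence locally uniformly. For a Lipschitz cutoff function $\varphi$ of $r$,
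\[\int\varphi|\nabla u_j|^2\le\int|u_j|\big(|\nabla\varphi|+\varphi|H|\big)\to0,\]
which is a contradiction.

So all planes of $\mathcal S$ lie in an $n$-dimensional subspace $W$. By \eqref{eq:radial}, $r\,d(F_j/r)$ differs from the orthogonal projection onto $\Pi_j$ by a bounded term which tends to zero in measure. The gradient of the $W^\perp$-component of $F_j/r$ thus tends to zero in $L^1$ on annuli. By the Poincar\'e inequality, this component of $F_\infty/r$ is locally constant away from the vertex. The punctured cone is connected, so it equals a constant $e$. As $|F_\infty|=r$, the image lies in $\mathcal C$.
\end{proof}

\subsection{Expanding limits}

\begin{proof}[Proof of Theorem \ref{thm:limit}(iii)]
By Theorem \ref{thm:time} we have $T=\infty$. Letting $r\to\infty$ in \eqref{eq:vol} and using volume comparison shows that $\vol_tB_t(p,r)\ge v\omega_nr^n$ for all $p$, $r$ and $t$.

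Suppose $t|A|^2$ were not bounded in terms of $n$, $N$ and $v$. We could then find a sequence of such flows, and points $(x_j,t_j)$, at which $t|A|^2$ tends to infinity and is at least half its supremum over $M\times[0,t_j]$. Rescaling the flows on $[t_j/2,t_j]$ would give a nonflat pinched ancient flow with bounded curvature and Euclidean volume growth. This contradicts Proposition \ref{prop:ancient}. Hence $|A|^2\le C/t$.

If $v=1$ then $M$ is flat, so $A=0$ by \eqref{eq:two}. Assume $v<1$ and $F_0(o)=0$, and take any $\lambda_j\to0$. The flows $\lambda_jF(\cdot,\lambda_j^{-2}t)$ based at $o$ subconverge on $(0,\infty)$ to a complete pinched flow $\hat M_t$. By \eqref{eq:dist}, $\hat M_t$ has the same asymptotic cone as $M$. It therefore has asymptotic volume ratio $v$ and is not flat. By \eqref{eq:disp}, \eqref{eq:dist} and Proposition \ref{prop:round}, it lies within distance $C\sqrt t$ of $\mathcal C$.

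A linear function vanishing on $W+\R e$ restricts to a solution of the heat equation which is $O(\sqrt t)$, and so vanishes. It follows that $e\neq0$ and that $\hat M_t$ is a hypersurface in $W+\R e$. It has nonnegative sectional curvature and is not flat, so by Sacksteder's theorem \cite{Sac} it is embedded as the boundary of a convex set.

Let $\Omega$ be the recession cone of this set. Its boundary lies in $\mathcal C$, and has positive $n$-dimensional measure because $v>0$. Hence $|e|<1$. The round cone $\mathcal C$ contains no $n$-dimensional convex set, so $\Omega$ has interior points. Invariance of domain now gives $\partial\Omega=\mathcal C$.

Thus $\hat M_t$ is an entire graph over $W$ with uniformly bounded gradient, and it converges uniformly to $\mathcal C$ as $t\to0$. By the comparison principle there is only one such graphical flow. It inherits the invariance of $\mathcal C$ under rotations and dilations, and is the expander of Ecker--Huisken \cite{EH89}. The opening angle is determined by $v=(1-|e|^2)^{(n-1)/2}$. Up to a rotation of $\R^N$, the limit is therefore independent of the sequence $\lambda_j$.
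\end{proof}

\end{document}
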